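\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{question}{Question}
\newtheorem*{rmkk}{Remark}
\newtheorem{claim}[thm]{Claim}

\renewcommand{\labelenumi}{(\roman{enumi})}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\length}{length}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\cE}{\mathcal{E}}
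\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title[Resolving sheaves on three-dimensional stacks]{Resolving coherent sheaves on smooth three-dimensional stacks in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14A20 (primary), 14F22, 14G17, 14J60 (secondary)}
\keywords{Resolution property; quotient stack; Brauer group; wild stack}

\begin{abstract}
We prove that every coherent sheaf on a smooth algebraic stack of dimension at most $3$, of finite type and with finite diagonal over a field of positive characteristic, is a quotient of a vector bundle. The stabilizers may be wild or non-reduced, and the coarse moduli space need not be a scheme. Hence these stacks are global quotients, and their cohomological Brauer classes come from Azumaya algebras.
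\end{abstract}

\maketitle

\section{Introduction}
An algebraic stack is given by local charts, while many of the tools for computing on it need global vector bundles. If the coarse moduli space has an ample line bundle, then twisting by it is the standard way to pass from local to global. But the coarse moduli space is in general only an algebraic space, and even on a smooth separated algebraic space all divisors may pass through one point (see \cite[\S 2]{FWZ24}). It is then far from clear where vector bundles should come from, especially those on which the generic stabilizer acts non-trivially.

Here is the precise problem. A noetherian algebraic stack has the \emph{resolution property} if each of its coherent sheaves is a quotient of a vector bundle. Totaro asked whether this holds for stacks with affine diagonal that have quasi-finite stabilizers, or that are smooth over a field (see \cite[Questions 1 and 2]{Tot04}). Smooth stacks with finite diagonal fall under both questions.

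\vspace{0.7em}

The published positive answers mostly assume that the coarse moduli space is a scheme or that the dimension is at most $2$. A smooth separated Deligne--Mumford stack has the resolution property if its generic stabilizer is trivial and its coarse moduli space is a scheme (see \cite[Theorem 1.2]{Tot04}), or if its coarse moduli space is quasi-projective (see \cite{KV04,BHM21,OO25}). Separated surfaces have it by \cite{SV04,Gro12}, and so do normal separated tame stacks of dimension $2$ by \cite[Theorem 1]{Mat21}. Mathur and Schr\"oer proved it away from codimension $3$ for reduced separated excellent schemes. They point to smooth three-dimensional algebraic spaces, and to stacks with finite diagonal, as open cases (see \cite[\S 1]{MS23}).

We settle the problem in dimension $3$ and positive characteristic, with no condition on the finite stabilizers or on the coarse moduli space.
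\begin{thmx}[Theorem \ref{thm:main} and Lemma \ref{lem:field}]\label{thmA}
Let $k$ be a field of characteristic $p>0$. Let $\sX$ be a smooth algebraic stack of finite type over $k$, with finite diagonal and of dimension at most $3$. Then $\sX$ has the resolution property.
\end{thmx}
The stabilizers, including the generic one, can be arbitrary finite group schemes such as $\mathbf{Z}/p$, $\mu_p$ or $\alpha_p$. By Totaro's characterization of the resolution property, $\sX$ is the quotient of a quasi-affine scheme by some $\mathrm{GL}_n$ (see Corollary \ref{cor:quotient}). For these stacks this answers the question of Edidin, Hassett, Kresch and Vistoli \cite{EHKV01} of which stacks are quotient stacks.

The proof of Theorem \ref{thmA} runs as follows. Any coherent sheaf is a quotient of a reflexive sheaf $\cF$. In dimension $3$, the failure of $\cF$ to be locally free is measured by a local cohomology module of finite length. We lower this length by passing to the kernel of a surjection $\cF \to \cK$, where $\cK$ is a Cohen--Macaulay sheaf on a surface through the singular points of $\cF$. Two facts make such a surjection available. First, a normal surface has reflexive sheaves of rank $1$ that are as positive as we like, even when it is not projective, and they need only a bounded number of local generators. Second, Frobenius lets us give $\cF$ arbitrarily large free local summands at a bounded cost in local cohomology.

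Two of the ingredients are classical. Frobenius raises the rank of a module and preserves finite length local cohomology; this underlies the construction of graded Cohen--Macaulay modules by Hartshorne and Peskine--Szpiro (see \cite{Hoc75}, and also \cite{Sch14}). Kernels of general surjections are used to improve twisted sheaves in de Jong's proof of Gabber's theorem \cite{dJ}, and elementary transformations serve the same purpose in \cite{Mat22}.

\vspace{0.7em}

Since generic stabilizers are allowed, Theorem \ref{thmA} applies to gerbes. It therefore bears on Grothendieck's question \cite{Gro68} whether the Brauer group $\Br$ of Azumaya algebras equals the torsion subgroup $\Br'$ of $H^2(-,\mathbf{G}_m)$. Equality holds for schemes with an ample line bundle by Gabber's theorem (see \cite{dJ}). Mathur proved it for separated surfaces and, under mild hypotheses, away from codimension $3$ (see \cite{Mat22}).
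\begin{thmx}[Corollary \ref{cor:brauer}]\label{thmB}
Let $\sX$ be as in Theorem \ref{thmA}. Then $\Br(\sX)=\Br'(\sX)$. In particular, this holds for every smooth separated algebraic space of finite type and of dimension $3$ over a field of positive characteristic.
\end{thmx}
\begin{rmkk}
The characteristic is used only in \S\ref{sec:frobenius}. The bound on the dimension is used twice: reflexive sheaves have isolated singularities, and the divisors along which we modify them become Cohen--Macaulay after normalization and are dominated by projective varieties through maps that are isomorphisms outside finitely many points, after compactifying.
\end{rmkk}
Both uses of the dimension break down for fourfolds, so our argument leaves the following open.
\begin{question}
Does Theorem \ref{thmA} remain true without the bound on the dimension?
\end{question}

\vspace{0.7em}

The paper is organized as follows. In \S\ref{sec:reflexive}, we choose suitable charts and show that every coherent sheaf is a quotient of a reflexive one. In \S\ref{sec:frobenius}, we use Frobenius to create free local summands. In \S\ref{sec:surfaces}, we construct positive reflexive sheaves on normal surfaces. In \S\ref{sec:bundles}, we combine these results to prove Theorem \ref{thmA} over an algebraically closed field. Other base fields are treated in \S\ref{sub:field} and Theorem \ref{thmB} is deduced in \S\ref{sub:applications}.

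\subsection*{Notation}
Until \S\ref{sub:field}, the field $k$ is algebraically closed of characteristic $p>0$, and $\sX$ is a smooth connected algebraic stack of finite type over $k$, with finite diagonal and of dimension $3$. Let $q: \sX \to X$ be its coarse moduli space (see \cite{KM97}). Thus $X$ is a separated algebraic space of finite type and $q$ is a proper universal homeomorphism.

For $x \in \sX(k)$ put $B_x:=\widehat{\cO}_{X,q(x)}$ and $\sX_x:=\sX \times_X \Spec(B_x)$. If $\cF$ is a coherent sheaf on $\sX$, then $\cF_x$ is its pullback to $\sX_x$ and $\cF(x)$ is its fiber at $x$. We view $\cF(x)$ both as a vector space and as the restriction of $\cF_x$ to the residual gerbe at $x$, so it is a quotient of $\cF_x$ killed by the maximal ideal of $B_x$. Every non-empty closed subset of $\sX_x$ contains $x$. By Nakayama's lemma, a morphism of coherent sheaves on $\sX_x$ is therefore surjective if it is surjective on the fibers at $x$.

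\section{Reflexive sheaves}\label{sec:reflexive}
The aim of this section is the following first approximation to Theorem \ref{thmA}.
\begin{prop}\label{prop:reflexive}
Every coherent sheaf on $\sX$ is a quotient of a reflexive coherent sheaf.
\end{prop}
As $\sX$ need not be Deligne--Mumford, it may have no \'etale atlas. We begin by setting up a substitute, which is used throughout the paper.

\subsection{Charts}
\begin{lem}\label{lem:charts}
There exist
\begin{enumerate}
\item
a smooth affine scheme $W$ of pure dimension $3$ with a quasi-finite, flat and surjective morphism $W \to \sX$, and
\item
a normal integral separated scheme $Z$ with a finite surjective morphism $\pi: Z \to \sX$ that lifts to $W$ Zariski-locally on $Z$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $x \in \sX(k)$. Choose a smooth morphism $U \to \sX$ of some relative dimension $d$ from an affine scheme, and a point $u \in U(k)$ over $x$. The preimage $O \subseteq U$ of $x$ is closed of dimension $d$. Since $k$ is infinite, some regular system of parameters of $\cO_{U,u}$ has $d$ members that form a system of parameters of $\cO_{O,u}$. Near $u$ they cut out a smooth threefold that is quasi-finite over $\sX$. It is flat over $\sX$: after pulling back to a smooth atlas we have a quasi-finite morphism between smooth schemes of the same dimension. In particular its image is open. We take for $W$ the disjoint union of finitely many such affine threefolds covering $\sX$.

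(ii) By \cite[Theorem 2.7]{EHKV01}, a stack of finite type over a field with quasi-finite diagonal receives a finite surjective morphism from a scheme $Z_0$. Since $\sX$ is irreducible and separated, we may take $Z_0$ integral, and it is separated. The morphism $W \times_{\sX} Z_0 \to Z_0$ is affine, quasi-finite, flat and surjective. Let $L$ be a finite normal extension of $k(Z_0)$ into which all residue fields of its generic fiber embed, and let $Z$ be the normalization of $Z_0$ in $L$.

Give the irreducible components of $W \times_{\sX} Z$ their reduced structure. Each of them dominates $Z$ by flatness, and is birational to $Z$ by the choice of $L$. By Zariski's main theorem each maps to $Z$ by an open immersion. These open subschemes cover $Z$ and come with lifts to $W$.
\end{proof}
We fix $W$ and $\pi: Z \to \sX$ from now on. For $w \in W(k)$ put $R_w:=\widehat{\cO}_{W,w}$. This is a regular local ring of dimension $3$ with residue field $k$.

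We recall some facts about such a ring $(R,\fm)$. A finite $R$-module $E$ is reflexive if and only if it is locally free on the punctured spectrum and $H^0_{\fm}(E)=H^1_{\fm}(E)=0$. In this case $E$ has projective dimension at most $1$ and $\Ext^1_R(E,R)$ has finite length. By local duality $H^2_{\fm}(-)$ is the Matlis dual of $\Ext^1_R(-,R)$ on finite modules. So for reflexive $E$ the modules $H^2_{\fm}(E)$ and $\Ext^1_R(E,R)$ have the same length, which is zero exactly when $E$ is free.
\begin{defn}
For a coherent sheaf $\cF$ on $\sX$ and $w \in W(k)$, write $H^i_w(\cF)$ for the local cohomology of $\cF|_W$ at $w$. If $\cF$ is reflexive, its \emph{defect} is
\[
\delta(\cF):=\sum_{w \in W(k)} \length H^2_w(\cF).
\]
\end{defn}
Reflexivity and local freeness can be checked on $W$. Hence $\delta(\cF)$ is finite, and it vanishes if and only if $\cF$ is a vector bundle.

\subsection{Local generators}
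Let $w \in W(k)$ lie over $x \in \sX(k)$. Since $W \to X$ is quasi-finite and separated, $\Spec(R_w)$ is an open and closed subscheme of $W \times_X \Spec(B_x)$ and is finite over $\Spec(B_x)$. The induced morphism
\[
\rho_w: \Spec(R_w) \to \sX_x
\]
is flat. It is finite because $\sX$ has finite diagonal, and it is surjective because its image is open and contains $x$. Therefore
\[
\cP_w:=\rho_{w*}R_w
\]
is a sheaf of algebras on $\sX_x$ that is locally free of positive rank. On a wild stack a vector bundle need not be a projective object, even locally. The sheaves $\cP_w$ are, and they take over the role of the free module of rank $1$.
\begin{lem}\label{lem:generator}
The functor $\Hom(\cP_w,-)$ is exact on coherent sheaves on $\sX_x$, and every such sheaf is a quotient of a finite direct sum of copies of $\cP_w$.
\end{lem}
\begin{proof}
Let $\cE$ be coherent on $\sX_x$. The sheaf $\sHom(\cP_w,\cE)$ is a coherent $\cP_w$-module, so it equals $\rho_{w*}N(\cE)$ for a finite $R_w$-module $N(\cE)$. Taking global sections gives $N(\cE)=\Hom(\cP_w,\cE)$. The functors $\sHom(\cP_w,-)$ and $\rho_{w*}$ are both exact and faithful, hence so is $N$.

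Let $\cE' \subseteq \cE$ be the sum of the images of all morphisms $\cP_w \to \cE$. It is a finite sum as $\sX_x$ is noetherian. We have $N(\cE')=N(\cE)$, so $N(\cE/\cE')=0$ and $\cE'=\cE$.
\end{proof}
\begin{rmk}\label{rmk:summand}
Let $Y$ be a scheme finite over $Z$, let $\nu: Y \to \sX$ be the composition with $\pi$, and let $\cN$ be coherent on $Y$. The scheme $Y \times_X \Spec(B_x)$ is the disjoint union of the $\Spec(\widehat{\cO}_{Y,y})$ for $y \in Y(k)$ over $x$. By Lemma \ref{lem:charts} (ii), each morphism $\Spec(\widehat{\cO}_{Y,y}) \to \sX_x$ factors through some $\rho_w$. This makes the completed stalk $\widehat{\cN}_y$ a finite $R_w$-module, and $\rho_{w*}\widehat{\cN}_y$ is a direct summand of $(\nu_*\cN)_x$.
\end{rmk}

\subsection{Proof of Proposition \ref{prop:reflexive}}
We need a standard fact on symbolic powers, which goes back to Zariski.
\begin{lem}\label{lem:symbolic}
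Let $Y$ be a normal affine variety and let $D \subseteq Y$ be a reduced Weil divisor. Any ideal $I$ whose zero set lies in $D$ contains $\cO_Y(-nD)$ for $n \gg 0$.
\end{lem}
\begin{proof}
By primary decomposition we may assume that $I$ is $\mathfrak{q}$-primary, say $\mathfrak{q}^a \subseteq I$. The prime $\mathfrak{q}$ contains the ideal $\mathfrak{p}$ of a component of $D$. The completion $A$ of $\cO_{Y,\mathfrak{q}}$ is a domain, as $Y$ is normal and excellent. Choose a prime $\mathfrak{P} \subseteq A$ lying over $\mathfrak{p}$. By Krull's intersection theorem in $A_{\mathfrak{P}}$, the symbolic powers $\mathfrak{P}^{(n)}$ have intersection zero.

Chevalley's theorem \cite[Chapter VIII, Theorem 13]{ZS60} says that in a complete noetherian local ring, a descending sequence of ideals with intersection zero is eventually contained in any given power of the maximal ideal. So for $n \gg 0$ we have
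\[
\cO_Y(-nD) \subseteq \mathfrak{p}^{(n)} \subseteq \mathfrak{P}^{(n)} \cap \cO(Y) \subseteq \mathfrak{q}^aA \cap \cO(Y) \subseteq I. \qedhere
\]
\end{proof}
\begin{proof}[Proof of Proposition \ref{prop:reflexive}]
Let $\cG$ be coherent on $\sX$. The morphism $W \to \sX$ is representable, quasi-finite and separated. By Zariski's main theorem \cite[Th\'eor\`eme 16.5]{LMB00} it factors as an open immersion $j: W \to \sY$ followed by a finite morphism $\tau: \sY \to \sX$. Replacing $\sY$ by the normalization of the closure of $W$, we may assume that $\sY$ is normal and $W$ is dense in it. The morphism $j$ is affine, since $W$ is affine and $\sY$ has affine diagonal. Hence the reduced complement $D$ of $W$ is empty or of pure codimension $1$ (see \cite[Corollaire 21.12.7]{EGA}). Let $\cI_D$ be its ideal sheaf.

Let $\cG'$ be the coherent sheaf on $\sY$ with $\tau_*\cG'=\sHom(\tau_*\cO_{\sY},\cG)$. As $W$ is affine, there is a surjection $\cO_W^{\oplus a} \to \cG'|_W$. We have $j_*j^*\cG'=\varinjlim_m \sHom(\cI_D^m,\cG')$, as one sees on a smooth affine atlas. So this surjection extends to a morphism $(\cI_D^m)^{\oplus a} \to \cG'$ for some $m$. Lemma \ref{lem:symbolic}, applied on the same atlas, gives an $n$ with $\cO_{\sY}(-nD) \subseteq \cI_D^m$. We obtain a morphism
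\[
\theta: \cF:=\tau_*\cO_{\sY}(-nD)^{\oplus a} \to \sHom(\tau_*\cO_{\sY},\cG) \to \cG,
\]
where the second arrow is evaluation at $1$. The sheaf $\cF$ is torsion-free and satisfies $(S_2)$, because $\tau$ is finite and every component of $\sY$ dominates $\sX$. Thus $\cF$ is reflexive.

It remains to see that $\theta_x$ is surjective for each $x \in \sX(k)$. Choose $w \in W(k)$ over $x$. Then $\Spec(R_w)$ is open in $\sY \times_X \Spec(B_x)$, and it is also closed there since it is finite over $\sX_x$. On the corresponding direct summand of $\cF_x$, the morphism $\theta_x$ is the composition
\[
\cP_w^{\oplus a} \to \sHom(\cP_w,\cG_x) \to \cG_x.
\]
The first arrow is surjective by construction. The second is surjective because $\rho_w$ is finite and faithfully flat, so that $\cO_{\sX_x} \to \cP_w$ is locally split.
\end{proof}

\section{Free summands}\label{sec:frobenius}
Each of the modifications in \S\ref{sec:bundles} will use up some copies of $\cP_w$ at every point. We keep count of them as follows.
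\begin{defn}
Let $f \geq 0$ be an integer. A surjection $\theta: \cF \to \cG$ of coherent sheaves on $\sX$ is \emph{$f$-free} if for every $x \in \sX(k)$ there is a point $w \in W(k)$ over $x$ such that $\cF_x$ has a direct summand that is isomorphic to $\cP_w^{\oplus f}$ and contained in $\ker(\theta_x)$.
\end{defn}
In this section we show that $f$ can be made arbitrarily large while the defect stays fixed.
\begin{prop}\label{prop:frobenius}
Let $\cG$ be a coherent sheaf on $\sX$. There exist an integer $\delta$ and a finite set $T$ of closed points of $\sX$ with the following property. For every $f$ there is an $f$-free surjection $\cF \to \cG$, where $\cF$ is reflexive, locally free outside $T$, and of defect $\delta$.
\end{prop}
The local input is that a reflexive module of large rank and small local cohomology is mostly free.
\begin{lem}\label{lem:free}
Let $(R,\fm)$ be a regular local ring of dimension $3$ and let $E$ be a finite reflexive $R$-module with $\length H^2_{\fm}(E)=\ell$. Then $E$ has a free direct summand of rank at least $\rk(E)-3\ell$.
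\end{lem}
\begin{proof}
As $E$ has projective dimension at most $1$, the functor $\Ext^1_R(E,-)$ is right exact. Since $\fm$ is a quotient of $R^{\oplus 3}$, the module $\Ext^1_R(E,\fm)$ has length at most $3\ell$. Consider the exact sequence
\[
\Hom_R(E,R) \to \Hom_R(E,R/\fm) \to \Ext^1_R(E,\fm).
\]
The middle term has dimension at least $\rk(E)$, so the image of the first arrow has some dimension $f \geq \rk(E)-3\ell$. Lifting a basis of this image gives a morphism $E \to R^{\oplus f}$ that is surjective modulo $\fm$. It is therefore surjective, and it splits.
\end{proof}
\begin{proof}[Proof of Proposition \ref{prop:frobenius}]
Let $\Fr$ be the absolute Frobenius of $Z$. For $e \geq 0$ put
\[
\cN_e:=\Fr^e_*\cO_Z \text{ and } \cE_e:=\pi_*\cN_e.
\]
The sheaf $\cN_e$ is coherent, torsion-free of rank $p^{3e}$, and satisfies $(S_2)$. Hence $\cE_e$ is reflexive.

For $z \in Z(k)$ let $\ell_z$ be the length of the local cohomology module $H^2_z(\cO_Z)$. As $Z$ is a normal threefold, $\ell_z$ is finite, and it vanishes outside the finite set of points where $Z$ is not Cohen--Macaulay. We have $H^2_z(\cN_e)=\Fr^e_*H^2_z(\cO_Z)$ and $k$ is perfect, so
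\begin{equation}\label{eq:length}
\length H^2_z(\cN_e)=\ell_z \text{ for all } e.
\end{equation}

First we compute the defect of $\cE_e$. Let $h: Z':=Z \times_{\sX} W \to Z$ be the projection. It is quasi-finite and flat, and $\cE_e|_W$ is the pushforward of $h^*\cN_e$ along the finite morphism $Z' \to W$. For $w \in W(k)$ this gives
\[
H^2_w(\cE_e)=\bigoplus_{z' \mapsto w} H^2_{h(z')}(\cN_e) \otimes_{\cO_{Z,h(z')}} \cO_{Z',z'}.
\]
By flatness and \eqref{eq:length}, the summand at $z'$ has length $\ell_{h(z')}$ times the length of the fiber of $h$ at $z'$. So neither $\delta(\cE_e)$ nor the set of points where $\cE_e$ fails to be locally free depends on $e$.

Next we find the free summands. Let $\ell:=\max_z \ell_z$. Given $x \in \sX(k)$, choose $z \in Z(k)$ over $x$ and let $E$ be the completed stalk of $\cN_e$ at $z$. By Remark \ref{rmk:summand} there is a $w$ over $x$ such that $\rho_{w*}E$ is a direct summand of $(\cE_e)_x$. The homomorphism $R_w \to \widehat{\cO}_{Z,z}$ is finite, and both rings are normal domains of dimension $3$. Hence $E$ is a reflexive $R_w$-module of rank at least $p^{3e}$. By \eqref{eq:length} and Lemma \ref{lem:free}, the sheaf $(\cE_e)_x$ has a direct summand $\cP_w^{\oplus f}$ as soon as $p^{3e}-3\ell \geq f$. This condition on $e$ is independent of $x$.

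Finally, let $\theta_0: \cF_0 \to \cG$ be a surjection from a reflexive sheaf, as in Proposition \ref{prop:reflexive}. Then the surjections $(\theta_0,0): \cF_0 \oplus \cE_e \to \cG$ for $e \gg 0$ have the required properties.
\end{proof}

\section{Positivity on normal surfaces}\label{sec:surfaces}
A surface mapping finitely to $\sX$ need not be quasi-projective. In this section we show that reflexive sheaves of rank $1$ can stand in for high powers of an ample line bundle. No stacks are involved.
\begin{prop}\label{prop:surface}
Let $S$ be a normal separated scheme of finite type over $k$ and of pure dimension $2$. Let $\cE$ be a coherent sheaf on $S$ and let $d \geq 1$. Then there exist a reflexive sheaf $\cM$ of rank $1$ on $S$ and a finite-dimensional subspace $V \subseteq \Hom(\cE,\cM)$ such that
\[
V \to \sHom(\cE,\cM) \otimes \cO_S/\cJ
\]
is surjective for every ideal sheaf $\cJ \subseteq \cO_S$ of colength at most $d$.
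\end{prop}
\begin{proof}
We may assume that $S$ is connected. By Nagata's theorem $S$ is open in a normal proper surface, and $\cE$ extends to a coherent sheaf there. So we may also assume that $S$ is proper.

Choose a birational morphism $r: \tilde S \to S$ from a smooth projective surface, and a very ample divisor $H$ on $\tilde S$. Since $S$ is normal, $r$ fails to be an isomorphism only over a finite set $\Sigma$, and $r^{-1}(\Sigma)$ is the support of a reduced divisor $C$. The sheaf $\cV:=(r^*\cE)^{\vee}$ is reflexive on a smooth surface, hence locally free. For $m \geq 0$ define
\[
\cM_m:=(r_*\cO_{\tilde S}(mH))^{\vee\vee}, \quad \cH_m:=\sHom(\cE,\cM_m), \quad \cH'_m:=r_*\cV(mH).
\]
Local sections of $\cM_m$ extend uniquely across $\Sigma$, so the same is true for $\cH_m$. Thus $\cH_m$ is the pushforward of $\cV(mH)$ from $\tilde S-C \cong S-\Sigma$ to $S$. In particular
\[
\cH'_m \subseteq r_*\cV(mH+cC) \subseteq \cH_m \text{ for all } c \geq 0,
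\]
and $\cH_m/\cH'_m$ has finite length. Let $\cI$ be the $d$-th power of the ideal sheaf of $\Sigma$.
\begin{claim}\label{claim:deep}
For $m \gg 0$ we have $\cH'_m \subseteq \cI\cH_m$.
\end{claim}
\begin{proof}
Choose $c \geq 0$ with $\cO_{\tilde S}(-cC) \subseteq \cI\cO_{\tilde S}$. We can work over one member of a finite affine open cover of $S$. Over it, generators of $\cI$ give an exact sequence
\[
0 \to \mathcal{R} \to \cO_{\tilde S}^{\oplus a} \to \cI\cO_{\tilde S} \to 0.
\]
Tensor it with $\cV(mH+cC)$ and apply $r_*$. For $m \gg 0$ we have $R^1r_*(\mathcal{R} \otimes \cV(mH+cC))=0$ by Serre vanishing. This gives the equality in
\[
\cH'_m \subseteq r_*\big(\cI\cO_{\tilde S} \otimes \cV(mH+cC)\big)=\cI \cdot r_*\cV(mH+cC) \subseteq \cI\cH_m. \qedhere
\]
\end{proof}
Fix $m$ so large that Claim \ref{claim:deep} holds, that $H^1(\tilde S,\cV(mH))=0$, and that $\cV((m-d)H)$ is globally generated. We show that $\cM:=\cM_m$ and $V:=H^0(S,\cH_m)$ have the stated property.

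Let $\cJ$ have colength at most $d$. Write $\cO_S/\cJ=\cO_S/\cJ_0 \oplus \cO_S/\cJ_1$, where the first summand is supported on $\Sigma$ and the second away from $\Sigma$. Then $\cI \subseteq \cJ_0$, and hence $\cH'_m \subseteq \cJ_0\cH_m$ by Claim \ref{claim:deep}.

By the Leray spectral sequence, $H^1(S,\cH'_m)$ injects into $H^1(\tilde S,\cV(mH))=0$. So $V$ surjects onto the finite length sheaf $\cH_m/\cH'_m$, and therefore onto $\cH_m/\cJ_0\cH_m$.

The subspace $H^0(\tilde S,\cV(mH)) \subseteq V$ maps to zero in $\cH_m/\cJ_0\cH_m$. It surjects onto $\cH_m/\cJ_1\cH_m$, because $\cV((m-d)H)$ is globally generated and the sections of $\cO_{\tilde S}(dH)$ restrict surjectively to any subscheme of length at most $d$. Together these two statements show that $V$ surjects onto $\cH_m/\cJ\cH_m$.
\end{proof}

\section{Vector bundles}\label{sec:bundles}
We can now prove the essential case of Theorem \ref{thmA}.
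\begin{thm}\label{thm:main}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let $\sX$ be a smooth connected algebraic stack of finite type over $k$, with finite diagonal and of dimension $3$. Then every coherent sheaf on $\sX$ is a quotient of a vector bundle.
\end{thm}
The proof has two parts. Suppose we are given a surface through the singular points of a reflexive sheaf.
\begin{itemize}
\item
The torsion sheaves coming from this surface need at most $\mu$ local generators, however positive they are (Lemma \ref{lem:torsion}).
\item
One elementary transformation along the surface lowers the defect and uses up at most $\mu$ free summands (Proposition \ref{prop:step}).
\end{itemize}
By Proposition \ref{prop:frobenius} we can start with enough free summands to bring the defect down to zero.

\subsection{Torsion sheaves}
Fix a non-empty finite set $T$ of closed points of $\sX$. For each point of $T$ choose an integral closed surface in $Z$ through one of its preimages. Let $S$ be the disjoint union of the normalizations of these surfaces and let
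\[
\nu: S \to Z \to \sX
\]
be the induced morphism. It is finite and its image contains $T$.
\begin{lem}\label{lem:torsion}
There is an integer $\mu \geq 1$ such that for every reflexive sheaf $\cM$ of rank $1$ on $S$, the sheaf $\cK:=\nu_*\cM$ has the following properties:
\begin{enumerate}
\item
$\cK|_W$ is Cohen--Macaulay of dimension $2$.
\item
$\dim_k \cK(x) \leq \mu$ for all $x \in \sX(k)$.
\end{enumerate}
\end{lem}
\begin{proof}
A reflexive sheaf on a normal surface has depth $2$ at every closed point. The sheaf $\cK|_W$ is obtained from $\cM$ by pulling back along the quasi-finite flat morphism $S \times_{\sX} W \to S$ and pushing forward along the finite morphism $S \times_{\sX} W \to W$. Both operations preserve depth and dimension, which gives (i).

The sheaves $\cM$ and $\cO_S$ are isomorphic at the generic points of $S$. So the $2$-cycle of $\cK|_W$ equals that of $(\nu_*\cO_S)|_W$. It is an effective divisor $\Delta$ on $W$ that does not depend on $\cM$. Let $\mu$ be the maximal multiplicity of $\Delta$ at a closed point of $W$.

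Let $w \in W(k)$ lie over $x$ and put $n:=\dim_k \cK(x)$. By (i) and the Auslander--Buchsbaum formula, the stalk of $\cK|_W$ at $w$ is the cokernel of an injective $n \times n$ matrix with entries in the maximal ideal. The determinant of this matrix is a local equation for $\Delta$, and it vanishes to order at least $n$ at $w$. Hence $n \leq \mu$.
\end{proof}
Locally, each of these sheaves detects some of the defect of any reflexive sheaf.
\begin{lem}\label{lem:detect}
Let $\cK$ be as in Lemma \ref{lem:torsion}. Let $\cF$ be a reflexive sheaf on $\sX$ that is not locally free at a point $x \in T$. Then there exist a point $w \in W(k)$ over $x$ and a morphism $\cF_x \to \cK_x$ such that the induced map $H^2_w(\cF) \to H^2_w(\cK)$ is non-zero.
\end{lem}
\begin{proof}
Choose $s \in S(k)$ over $x$ and put $N:=\widehat{\cM}_s$. By Remark \ref{rmk:summand} there is a $w$ over $x$ such that $\rho_{w*}N$ is a direct summand of $\cK_x$. Write $(R,\fm)$ for $R_w$ and put $E:=\rho_w^*\cF_x$. The $R$-module $E$ is reflexive and not free, so $M:=\Ext^1_R(E,R)$ is non-zero of finite length. The $R$-module $N$ is Cohen--Macaulay of dimension $2$, so it has a minimal resolution
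\begin{equation}\label{eq:resolution}
0 \to R^{\oplus n} \xrightarrow{A} R^{\oplus n} \to N \to 0,
\end{equation}
where $n \geq 1$ and $A$ has entries in $\fm$. This yields an exact sequence
\[
\Hom_R(E,N) \xrightarrow{\partial} M^{\oplus n} \xrightarrow{A} M^{\oplus n}.
\]
The matrix $A$ kills the socle of $M^{\oplus n}$, which is non-zero. So there is a $\psi: E \to N$ with $\partial(\psi) \neq 0$. As $\partial(\psi)$ is the pullback of the extension \eqref{eq:resolution} along $\psi$, the map $\Ext^1_R(\psi,R)$ is non-zero. By local duality $H^2_{\fm}(\psi) \neq 0$.

Let $\varphi: \cF_x \to \rho_{w*}N \subseteq \cK_x$ be adjoint to $\psi$. Then $\psi$ factors through $\rho_w^*\varphi$, and hence $H^2_{\fm}(\rho_w^*\varphi) \neq 0$.
\end{proof}

\subsection{Elementary transformations}
We keep $T$, $S$ and $\mu$ as above.
\begin{prop}\label{prop:step}
Let $\theta: \cF \to \cG$ be an $f$-free surjection with $f \geq \mu+2$. Assume that $\cF$ is reflexive, that it is locally free outside $T$, and that $\delta(\cF)>0$. Then there is a reflexive subsheaf $\cF' \subseteq \cF$ such that
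\begin{enumerate}
\item
$\cF'$ is locally free outside $T$ and $\delta(\cF')<\delta(\cF)$, and
\item
$\theta|_{\cF'}: \cF' \to \cG$ is an $(f-\mu)$-free surjection.
\end{enumerate}
\end{prop}
\begin{proof}
The morphism $g:=q \circ \nu: S \to X$ is finite. Let $d$ be the maximal length of its fibers over closed points. Apply Proposition \ref{prop:surface} to $\nu^*\cF$ and $d$. We obtain a sheaf $\cK:=\nu_*\cM$ and a finite-dimensional subspace
\[
V \subseteq \Hom(\nu^*\cF,\cM)=\Hom(\cF,\cK).
\]
For $x \in \sX(k)$, adjunction and flat base change give
\[
\Hom(\cF_x,\cK_x)=g_*\sHom(\nu^*\cF,\cM) \otimes_{\cO_X} B_x.
\]
This is a finite $B_x$-module. Taking for $\cJ$ the ideal of the fiber of $g$ over $q(x)$, we see that
\begin{equation}\label{eq:generation}
V \to \Hom(\cF_x,\cK_x) \otimes_{B_x} k \text{ is surjective for all } x \in \sX(k).
\end{equation}
\begin{claim}\label{claim:bertini}
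For general $\varphi \in V$ the morphism $(\theta,\varphi): \cF \to \cG \oplus \cK$ is surjective.
\end{claim}
\begin{proof}
Outside $\nu(S)$ we have $\cK=0$ and there is nothing to show. Let $\Gamma \subseteq S \times V$ be the closed set of pairs $(s,\varphi)$ such that $(\theta,\varphi)$ is not surjective at $\nu(s)$. Since $\dim S=2$, it suffices to prove that the fiber $\Gamma_s$ has codimension at least $3$ in $V$ for every $s \in S(k)$.

Put $x:=\nu(s)$ and let $\cP_w^{\oplus f} \subseteq \ker(\theta_x)$ be a direct summand of $\cF_x$. By Lemma \ref{lem:generator} the restriction map
\[
\Hom(\cF_x,\cK_x) \to \Hom(\cP_w,\cK(x))^{\oplus f}
\]
is surjective. Its target is killed by the maximal ideal of $B_x$, so by \eqref{eq:generation} it remains surjective on $V$. Let $(\varphi_1,\dots,\varphi_f)$ denote the image of $\varphi \in V$. If the images of the $\varphi_i$ span $\cK(x)$, then $\ker(\theta_x)$ surjects onto $\cK_x$, and so $\varphi \notin \Gamma_s$.

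If they do not span, then they are all killed by some non-zero linear form $\lambda$ on the vector space $\cK(x)$. By Lemma \ref{lem:generator}, $\cK(x)$ is a quotient of a direct sum of copies of $\cP_w$. So for fixed $\lambda$, the morphisms with image in $\ker(\lambda)$ form a proper subspace of $\Hom(\cP_w,\cK(x))$, and the $f$-tuples of such morphisms have codimension at least $f$. Up to scalars, $\lambda$ varies in a projective space of dimension at most $\mu-1$ by Lemma \ref{lem:torsion} (ii). Hence $\Gamma_s$ has codimension at least $f-\mu+1 \geq 3$.
\end{proof}
Choose a point $x_0 \in T$ at which $\cF$ is not locally free. By Lemma \ref{lem:detect} there is a $w_0$ over $x_0$ for which the $B_{x_0}$-linear map
\[
\Hom(\cF_{x_0},\cK_{x_0}) \to \Hom\big(H^2_{w_0}(\cF),H^2_{w_0}(\cK)\big)
\]
is non-zero. By \eqref{eq:generation} and Nakayama's lemma, $V$ generates its source as a $B_{x_0}$-module. So this map is non-zero on $V$. We can therefore fix a $\varphi \in V$ that satisfies Claim \ref{claim:bertini} and has $H^2_{w_0}(\varphi) \neq 0$. Define $\cF'$ by the exact sequence
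\[
0 \to \cF' \to \cF \xrightarrow{\varphi} \cK \to 0.
\]

(i) By Lemma \ref{lem:torsion} (i) the sheaf $\cK|_W$ has projective dimension at most $1$. Thus $\cF'$ is locally free wherever $\cF$ is. For $w \in W(k)$ the modules $H^i_w(\cF)$ and $H^i_w(\cK)$ vanish when $i \leq 1$, so
\[
H^0_w(\cF')=H^1_w(\cF')=0 \text{ and } H^2_w(\cF')=\ker\big(H^2_w(\cF) \to H^2_w(\cK)\big).
\]
Hence $\cF'$ is reflexive, and $\delta(\cF')<\delta(\cF)$ because the kernel is a proper submodule for $w=w_0$.

(ii) Since $(\theta,\varphi)$ is surjective, so are $\theta|_{\cF'}: \cF' \to \cG$ and $\varphi|_{\ker(\theta)}: \ker(\theta) \to \cK$. Let $x \in \sX(k)$. By assumption we can write
\[
\cF_x=\cP_w^{\oplus f} \oplus \cE \text{ and } \ker(\theta_x)=\cP_w^{\oplus f} \oplus \cE_0 \text{ with } \cE_0 \subseteq \cE.
\]
The vector space $\cK(x)$ has dimension at most $\mu$. So it is already spanned by the images of $\cE_0$ and of $\mu$ of the $f$ copies of $\cP_w$. Let $\mathcal{A}$ be the sum of these $\mu$ copies and let $\mathcal{B} \cong \cP_w^{\oplus (f-\mu)}$ be the sum of the others. Then $\varphi_x: \mathcal{A} \oplus \cE_0 \to \cK_x$ is surjective. By Lemma \ref{lem:generator} there is a morphism $\sigma: \mathcal{B} \to \mathcal{A} \oplus \cE_0$ with $\varphi_x \circ \sigma=\varphi_x|_{\mathcal{B}}$.

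The morphism $\mathrm{id}-\sigma: \mathcal{B} \to \cF_x$ has its image in $\cF'_x \cap \ker(\theta_x)$, and the projection $\cF_x \to \mathcal{B}$ is a retraction of it. So this image is a direct summand of $\cF'_x$ that is isomorphic to $\cP_w^{\oplus (f-\mu)}$ and contained in $\ker(\theta_x)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\cG$ be a coherent sheaf on $\sX$, and let $\delta$ and $T$ be given by Proposition \ref{prop:frobenius}. If $\delta=0$, that proposition already gives a surjection from a vector bundle. Otherwise $T$ is non-empty, and we choose $S$ and $\mu$ for $T$ as above. None of these choices involves $f$.

Now apply Proposition \ref{prop:frobenius} with $f:=\delta\mu+2$ to get an $f$-free surjection $\cF \to \cG$ with $\delta(\cF)=\delta$. We apply Proposition \ref{prop:step} repeatedly, as long as the defect is positive. After $i$ steps the defect is at most $\delta-i$ and the surjection is $(f-i\mu)$-free. If the defect is still positive, then $i \leq \delta-1$ and $f-i\mu \geq \mu+2$, so a further step is possible. After at most $\delta$ steps we reach a reflexive sheaf of defect zero, that is, a vector bundle, which surjects onto $\cG$. \qed

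\subsection{Passing to an arbitrary base field}\label{sub:field}
From now on $k$ is any field of characteristic $p>0$ and $\sX$ is as in Theorem \ref{thmA}.
\begin{lem}\label{lem:field}
Theorem \ref{thm:main} implies Theorem \ref{thmA}.
\end{lem}
\begin{proof}
Suppose first that $k$ is algebraically closed. We may assume that $\sX$ is connected, of dimension $n \leq 3$. Given a coherent sheaf on $\sX$, apply Theorem \ref{thm:main} to its pullback to $\sX \times \mathbf{A}^{3-n}$ and restrict the resulting surjection to $\sX \times \{0\}$.

For general $k$, let $\cG$ be coherent on $\sX$. Over an algebraic closure it becomes a quotient of a vector bundle. The bundle and the surjection are defined over a finite extension $k'/k$, say as $\cV \to b^*\cG$, where $b: \sX_{k'} \to \sX$ is the projection. Since $b$ is finite and flat, $b_*\cV$ is a vector bundle. It surjects onto $b_*b^*\cG \cong \cG^{\oplus [k':k]}$ and hence onto $\cG$.
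\end{proof}

\subsection{Applications}\label{sub:applications}
By \cite[Theorem 1.1]{Tot04}, a normal noetherian algebraic stack with affine stabilizers at closed points has the resolution property if and only if it is the quotient stack of a quasi-affine scheme by some $\mathrm{GL}_n$. Together with Theorem \ref{thmA} this gives the following.
\begin{cor}\label{cor:quotient}
Let $\sX$ be as in Theorem \ref{thmA}. Then $\sX \cong [U/\mathrm{GL}_n]$ for some $n$ and some quasi-affine scheme $U$ with an action of $\mathrm{GL}_n$.
\end{cor}
For the Brauer group we use the standard translation into twisted sheaves (see \cite[\S 3]{EHKV01}, and \cite[\S 1.2]{Mat21} for stacks). By the Kummer sequence in the fppf topology, a class $\alpha \in H^2(\sX,\mathbf{G}_m)$ killed by $n$ is induced by a $\mu_n$-gerbe $\sY \to \sX$. Every coherent sheaf on $\sY$ is the direct sum of its eigensheaves for the action of $\mu_n$. If $\sX$ is connected, then $\alpha$ lies in $\Br(\sX)$ if and only if $\sY$ carries a non-zero vector bundle of weight $1$.
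\begin{cor}\label{cor:brauer}
Let $\sX$ be as in Theorem \ref{thmA}. Then $\Br(\sX)=\Br'(\sX)$.
\end{cor}
\begin{proof}
We may assume that $\sX$ is connected. Let $\alpha$ and $\sY$ be as above. The classifying stack $\mathrm{B}\mu_n$ is smooth of dimension $0$ with finite diagonal, also when $p$ divides $n$. Therefore $\sY$ satisfies the hypotheses of Theorem \ref{thmA}.

Choose a morphism $y: \Spec(k') \to \sY$ with $k'/k$ finite. It is a finite morphism. The geometric fiber of $y_*k'$ at $y$ is a non-zero multiple of the regular representation of the stabilizer, so every character of $\mu_n$ occurs in it. Thus the weight $1$ part of $y_*k'$ is a non-zero coherent sheaf. By Theorem \ref{thmA} it is a quotient of a vector bundle on $\sY$. The weight $1$ part of this bundle is again a vector bundle, and it is non-zero. Hence $\alpha \in \Br(\sX)$.
\end{proof}

\end{document}
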